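\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Strictly singular operators without a West decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether every strictly singular operator is the sum of a compact and a quasinilpotent operator. We construct a separable Banach space and a strictly singular operator $T$ on it, with compact square, such that $T+K$ has infinitely many eigenvalues for every compact operator $K$. This gives a negative answer to West's decomposition problem for Riesz operators. The space is obtained by iterated extensions which force the Weyl numbers of all compact operators to decay, along a fixed sequence, faster than the eigenvalues of $T$. It also follows that the theorems of Olsen and Stampfli on compact perturbations fail in general Banach spaces.
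\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the gap between strict singularity and compactness, which F. L. Hern\'andez, E. M. Semenov and P. Tradacete have studied on the scale of $L_p$ spaces \cite{HST17,HST20}. We look at it from the side of spectral theory, and answer the question of whether the non-zero eigenvalues of a strictly singular operator can always be removed by a compact perturbation.

An operator is \emph{strictly singular} if it is not bounded below on any infinite dimensional subspace. T. Kato \cite{Kato} proved that a strictly singular operator $T$ on a complex Banach space $X$ is a \emph{Riesz operator}, that is, $\lambda I-T$ is Fredholm for every $\lambda\neq0$. Thus, as for compact operators, the non-zero spectrum of $T$ consists of isolated eigenvalues of finite algebraic multiplicity. The obvious examples of Riesz operators are the sums
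$$
T=K+Q,\qquad K\text{ compact},\quad Q\text{ quasinilpotent}.
$$
In 1966, T. T. West \cite{West} showed that on a Hilbert space there are no others, and such a sum is now called a \emph{West decomposition}. The West decomposition problem asks whether the same holds on every Banach space (see \cite{BMSW,DH}). Equivalently, it asks whether the quasinilpotent elements of the Calkin algebra $L(X)/K(X)$ can always be lifted to quasinilpotent operators.

Several positive results are known. C. Laurie and H. Radjavi \cite{LR} obtained the decomposition when the eigenvalues decrease fast enough. K. R. Davidson and D. A. Herrero \cite{DH} obtained it for all Riesz operators on a class of spaces which includes $c_0$ and $\ell_p$, $1\leq p<\infty$. H. Zhong \cite{Zhong} did so on every space which does not contain $\ell_1^n$'s uniformly. In particular, every strictly singular operator on $L_p$, $1<p<\infty$, is compact up to a quasinilpotent term. As far as we know, the general problem has remained open.

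We will show that the answer is negative. There are a separable Banach space $X$ and a strictly singular operator $T$ on $X$, with $T^2$ compact, such that
$$
T+K\ \text{ has infinitely many eigenvalues for every }K\in K(X).
$$
Moreover, no compact operator on $X$ has the same sequence of eigenvalues as $T$ (Theorem \ref{main}).

The closest precedent for the construction is G. Pisier's space \cite{Pisier}, on which every norm limit of finite rank operators is nuclear. From that work we take the scheme of iterating an amalgamation, which goes back to S. V. Kisliakov \cite{Kis}, while keeping a cotype inequality under control. However, such spaces fail the approximation property, and for West's problem one has to control \emph{all} compact operators. We achieve this by ending each chain of extensions with a piece of bad cotype, at a scale used nowhere else. We must also preserve a non-compact operator whose eigenvalues decay exactly at the critical rate, and this dictates the form of the extensions.

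We proceed as follows. Section \ref{s:prelim} collects the facts we need about Weyl numbers and almost orthogonal systems. In Section \ref{s:towers} we build the space and estimate the Weyl numbers of its compact operators (Theorem \ref{compact}). In Section \ref{s:West} we define $T$, and use Jensen's formula to prove that none of its compact perturbations is quasinilpotent.

\section{Preliminaries}\label{s:prelim}

All Banach spaces are complex. The unit vectors of $\ell_2$ and $\ell_q^N$ are denoted by $e_i$, and $q'$ is the exponent conjugate to $q$. The \emph{approximation numbers} of an operator $F$ defined on a Hilbert space, and the \emph{Weyl numbers} of an operator $A:X\to Y$, are
$$
a_k(F)=\inf_{\operatorname{codim}H<k}\|F|_H\|,\qquad x_k(A)=\sup\{a_k(Aw):\|w:\ell_2\to X\|\leq1\}.
$$
They are non-increasing in $k$, and
$$
x_1(A)=\|A\|,\qquad x_k(BA)\leq\|B\|x_k(A),\qquad x_{k+l-1}(A+B)\leq x_k(A)+x_l(B).
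$$
For $w:\ell_2^k\to Y$ we write
$$
\mu(w)=\frac1k\sum_{i=1}^k\|we_i\|.
$$
If $a_k(F)>t$, one can choose successively orthonormal vectors $h_1,\dots,h_k$ with $\|Fh_i\|>t$. Hence
\begin{equation}\label{mean}
x_k(A)\leq\sup\{\mu(Aw):\|w:\ell_2^k\to X\|\leq1\}.
\end{equation}
Suppose that $F$ acts between Hilbert spaces. If $a_k(F)>t$, the spectral theorem gives contractions $P$ and $U$ with $PFU=tI_{\ell_2^k}$. Also, if $P,U$ are Hilbert space operators and $PFU$ has rank at most $k$, its Hilbert--Schmidt norm satisfies
\begin{equation}\label{HS}
\|PFU\|_{HS}^2\leq\|P\|^2\|U\|^2\sum_{i\leq k}a_i(F)^2.
\end{equation}

For a Riesz operator $A$, let $(\lambda_k(A))$ be its non-zero eigenvalues, repeated according to algebraic multiplicity, ordered by non-increasing modulus, and followed by zeros if necessary. We will use A. Pietsch's form of Weyl's inequality (\cite{Pietsch}, see also \cite[Section 2.a]{Konig}).

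\begin{theorem}\label{Weyl}
There is an absolute constant $C\geq1$ such that, for every Riesz operator $A$ and every $m$,
$$
\prod_{k=1}^m|\lambda_k(A)|\leq C^m\prod_{k=1}^m x_{\lceil k/2\rceil}(A).
$$
\end{theorem}

Given $r>0$, take for $m$ the number of eigenvalues of modulus larger than $1/r$. This yields
\begin{equation}\label{logWeyl}
\sum_k\log^+\big(r|\lambda_k(A)|\big)\leq2\sum_k\log^+\big(Crx_k(A)\big).
\end{equation}
We also need a special case of the Weinstein--Aronszajn formula \cite[Chapter IV, \S6]{KatoBook}.

\begin{theorem}\label{WA}
Let $Q$ be a quasinilpotent operator on $X$, let $H$ be finite dimensional, and let $w:H\to X$ and $v:X\to H$ be operators. The zeros of the entire function
$$
z\mapsto\det\big(I_H-zv(I-zQ)^{-1}w\big)
$$
are the reciprocals of the non-zero eigenvalues of $Q+wv$, and their orders are the corresponding algebraic multiplicities.
\end{theorem}

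By a \emph{sign vector} in $\ell_2^k$ we mean a random vector $\gamma=(\gamma_i)_{i=1}^k$ with entries $\pm1$, defined on a finite probability space, whose mixed moments of orders two and four are those of independent symmetric signs.

\begin{lemma}\label{signs}
Let $\gamma$ be a sign vector in $\ell_2^k$.
\begin{enumerate}
\item $\|\E\phi\gamma\|\leq\frac43\|\phi\|_{4/3}$ for every scalar random variable $\phi$.
\item Every $h\in\ell_2^k$ can be written as $h=\E\phi_h\gamma$ with $\|\phi_h\|_\infty\leq2\|h\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi=\sum c_i\gamma_i$ we have $\|\xi\|_2=\|c\|_2$ and $\|\xi\|_4\leq3^{1/4}\|c\|_2$. This gives (1) by duality. H\"older's inequality gives $\|\xi\|_1\geq\|c\|_2/\sqrt3$, and (2) follows by extending the functional $\xi\mapsto\sum c_ih_i$ to the whole of $L_1$.
\end{proof}

The following parameters are fixed throughout:
$$
n_1=2^{64},\qquad m_j=n_j^{(j+1)^2},\qquad n_{j+1}=m_j^4,\qquad s_j=n_j^{1/4},\qquad \eps_j=n_j^{-1/32}.
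$$
Note that
\begin{equation}\label{param}
s_j\eps_j^2\geq2,\qquad \eps_{j+1}\leq\eps_j^{16},\qquad \sum_{i<j}m_i\leq2n_j^{1/4}.
\end{equation}
The vectors in the next lemma come from the dual BCH codes. The truncation in its second part is of the kind used for Kashin representations in \cite{LV}.

\begin{lemma}\label{frame}
Let $j\geq1$, $n=n_j$, $s=s_j$, $\eps=\eps_j$ and $N\in\{m_j,n_{j+1}\}$. There are vectors $g_1,\dots,g_N\in\ell_2^n$ with the following properties.
\begin{enumerate}
\item If $\omega$ is uniformly distributed on $\{1,\dots,N\}$, then $\sqrt n\,g_\omega$ is a sign vector.
\item Let $F$ be an operator from $\ell_2^n$ to a Hilbert space with $\sum_{i\leq s}a_i(F)^2\leq s\eps^2/2$. Then there is $G:\ell_2^N\to\ell_2^n$ such that $\|G\|\leq\sqrt2$, $Ge_\omega\neq0$ for at most $s$ indices, and
$$
\|Fg_\omega-FGe_\omega\|\leq\eps\qquad\text{for every }\omega.
$$
\end{enumerate}
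\end{lemma}

\begin{proof}
We have $N=n^r$ with $4\leq r\leq4(j+1)^2\leq s/2$. Let $\mathbb F$ be the field with $n$ elements, and $\chi:\mathbb F\to\{\pm1\}$ a non-trivial additive character. Index the vectors by $\omega\in\mathbb F^r$ and set
$$
g_\omega=n^{-1/2}\Big(\chi\big(\omega_1x+\omega_2x^3+\dots+\omega_rx^{2r-1}\big)\Big)_{x\in\mathbb F}.
$$
Averaging over $\omega_1$ shows that distinct coordinates are orthogonal random variables. The product of the coordinates at $x_1,\dots,x_4$ has mean zero unless $\sum x_i=\sum x_i^3=0$. In characteristic two these equations give $(x_1+x_2)(x_1+x_3)(x_2+x_3)=0$, so the $x_i$ are equal in pairs. This proves (1).

By Weil's bound \cite[Theorem 5.38]{LN}, $|\sum_x\chi(p(x))|\leq(\deg p-1)\sqrt n$ for every polynomial $p$ of odd degree. Hence $|\langle g_\omega,g_{\omega'}\rangle|\leq2r/\sqrt n\leq1/s$ for $\omega\neq\omega'$. For a set $E$ of indices, let $G_Ee_\omega=g_\omega$ if $\omega\in E$, and $G_Ee_\omega=0$ otherwise. Estimating the row sums of the Gram matrix, we get $\|G_E\|^2\leq2$ whenever $|E|\leq s$.

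Now let $E=\{\omega:\|Fg_\omega\|>\eps\}$. If $E$ had a subset $E'$ with $s$ elements, \eqref{HS} would give
$$
s\eps^2<\|FG_{E'}\|_{HS}^2\leq2\sum_{i\leq s}a_i(F)^2\leq s\eps^2.
$$
Thus $|E|<s$, and we can take $G=G_E$.
\end{proof}

\section{Compact operators on towers of extensions}\label{s:towers}

Fix a system $(g_\omega)$ for each $j$ and $N$ in Lemma \ref{frame}. Let $\eta=1/40$, and define $q_j\in(2,4)$ by
\begin{equation}\label{qj}
n_j^{\frac12-\frac1{q_j}}=2,\qquad\text{so that}\qquad m_j^{\frac12-\frac1{q_j}}=2^{(j+1)^2}.
\end{equation}

\begin{definition}
Let $Y$ be a Banach space and $u:\ell_2^{n_j}\to Y$ an operator with $\|u\|\leq\eta$. Let $W=\ell_q^N$, where either $(N,q)=(n_{j+1},2)$ or $(N,q)=(m_j,q_j)$. In the vector space $\widetilde Y=Y\oplus W$ consider the \emph{vertices}
$$
b_\omega=\eps_j^{-1}(ug_\omega-e_\omega),\qquad 1\leq\omega\leq N,
$$
and set
$$
\|\tilde y\|=\inf\Big\{\|y\|_Y+\|h\|_W+\sum_\omega|c_\omega|:\ \tilde y=y+h+\sum_\omega c_\omega b_\omega\Big\}.
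$$
We call $\widetilde Y$ an \emph{extension of order $j$ along $u$}. It is \emph{ordinary} in the first case and \emph{special} in the second. The \emph{free extension} of $Y$ is $Y\oplus_1W$ with $W=\ell_2$.
\end{definition}

For a linear map $A$ on an extension of order $j$, the definition gives
\begin{equation}\label{norm}
\|A\|=\max\Big\{\|A|_Y\|,\ \|A|_W\|,\ \max_\omega\|Ab_\omega\|\Big\},
\end{equation}
where $Y$ and $W$ carry their original norms. Also, by \eqref{qj},
\begin{equation}\label{sparse}
\|c\|_{q'}\leq2\|c\|_2\qquad\text{if $c$ has at most $s_j$ non-zero entries.}
\end{equation}

\begin{lemma}\label{extend}
Let $\widetilde Y$ be an extension of order $j$. Every $f\in Y^*$ has a linear extension $\tilde f$ to $\widetilde Y$ with
$$
\big\|(\tilde f(e_\omega))_\omega\big\|_{q'}\leq3\eta\|f\|,\qquad \max_\omega|\tilde f(b_\omega)|\leq\eta\|f\|.
$$
Consequently, $\widetilde Y$ is a Banach space containing $Y$ isometrically.
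\end{lemma}

\begin{proof}
Let $\|f\|=1$. The functional $F=\eta^{-1}fu$ has norm at most one, so by \eqref{param} we may apply Lemma \ref{frame}(2) to it. Put $\tilde f(e_\omega)=\eta FGe_\omega$. Then $|\tilde f(b_\omega)|\leq\eta$, and \eqref{sparse} gives the first estimate, with constant $2\sqrt2\,\eta$. By \eqref{norm}, $\|\tilde f\|=1$, so the inclusion of $Y$ is isometric. The functionals vanishing on $Y$ are bounded by \eqref{norm}, hence the seminorm of $\widetilde Y$ is a norm. It is complete since $Y$ has finite codimension.
\end{proof}

\begin{definition}
Consider a finite or infinite sequence $\ell_2=Y_0\subset Y_1\subset\cdots$ in which each space is a free, ordinary or special extension of the preceding one, and in which there is at most one special extension of each order. The completion $Y$ of $\bigcup_tY_t$ is called a \emph{tower}. Its \emph{summands} are $Y_0$ and the spaces $W$ added at the different steps.
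\end{definition}

Each summand, with its own norm, is mapped contractively into $Y$, and all vertices have norm at most one. For an operator $V:Y\to\ell_2^k$, let $[V]\in[0,\infty]$ be the supremum of the numbers
$$
\|Vb\|\qquad\text{and}\qquad\Big(\sum_i\|Ve_i\|^{q'}\Big)^{1/q'},
$$
where $b$ runs over all vertices, and $(e_i)$ is the unit vector basis of a summand with exponent $q$. The following estimate is modelled on the preservation of cotype in \cite{Pisier}.

\begin{proposition}\label{trace}
Let $Y$ be a tower and $\gamma$ a sign vector in $\ell_2^k$. For all operators $w:\ell_2^k\to Y$ and $V:Y\to\ell_2^k$ with $[V]<\infty$,
$$
|\tr(Vw)|\leq3[V]\,\E\|w\gamma\|.
$$
\end{proposition}

\begin{proof}
Assume that $[V]\leq1$. It suffices to find a random functional $\psi$ on $Y$ such that
\begin{equation}\label{psi}
\|\psi\|\leq3\ \text{ everywhere},\qquad Vy=\E\psi(y)\gamma\quad(y\in Y),
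\end{equation}
since then $\tr(Vw)=\E\psi(w\gamma)$. We define $\psi$ on $Y_t$ by induction on $t$.

On $Y_0$, and on the summand of a free extension, set $\psi(e_i)=\phi_{Ve_i}$, in the notation of Lemma \ref{signs}. This functional has norm at most $2$ on that summand, so \eqref{psi} holds on $Y_0$ and is preserved by free extensions.

Let now $Y_t=Y_{t-1}\oplus\ell_q^N$ be an extension of order $j$, and suppose that \eqref{psi} holds on $Y_{t-1}$. Applying Lemma \ref{extend} at each point of the probability space, we get an extension $\psi'$ with
$$
\big\|(\psi'(e_\omega))_\omega\big\|_{q'}\leq9\eta,\qquad|\psi'(b_\omega)|\leq3\eta.
$$
The operator $Uy=Vy-\E\psi'(y)\gamma$ vanishes on $Y_{t-1}$. Since $q'\geq4/3$, Lemma \ref{signs}(1) gives
\begin{gather*}
\Big(\sum_\omega\|Ue_\omega\|^{q'}\Big)^{1/q'}\leq1+\frac43\Big(\E\sum_\omega|\psi'(e_\omega)|^{q'}\Big)^{1/q'}\leq1+12\eta,\\
\|Ue_\omega\|=\eps_j\|Ub_\omega\|\leq\eps_j(1+4\eta).
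\end{gather*}
Define $\psi''=0$ on $Y_{t-1}$ and $\psi''(e_\omega)=\phi_{Ue_\omega}$, and let $\psi=\psi'+\psi''$ on $Y_t$. Then $Vy=\E\psi(y)\gamma$ for $y\in Y_t$, and
$$
\big\|(\psi(e_\omega))_\omega\big\|_{q'}\leq9\eta+2(1+12\eta)\leq3,\qquad|\psi(b_\omega)|\leq3\eta+2(1+4\eta)\leq3.
$$
By \eqref{norm}, this completes the induction. Finally, \eqref{psi} extends to $Y$ by continuity.
\end{proof}

Let $\Delta_k(Y)$ be the total dimension of the summands of $Y$ that come from special extensions of an order $j$ with $n_j<k$.

\begin{corollary}\label{cotype}
Let $Y$ be a tower and $k\geq1$.
\begin{enumerate}
\item If $V:Y\to\ell_2$ is an operator and $[PV]\leq B$ for every contraction $P:\ell_2\to\ell_2^k$, then $x_k(V)\leq3B/\sqrt k$.
\item For every $w:\ell_2^k\to Y$ and every sign vector $\gamma$ in $\ell_2^k$,
$$
\mu(w)\leq\frac{6\,\E\|w\gamma\|+\Delta_k(Y)\|w\|}{\sqrt k}.
$$
\end{enumerate}
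\end{corollary}

\begin{proof}
(1) If $0<t<x_k(V)$, there are contractions $w:\ell_2^k\to Y$ and $P:\ell_2\to\ell_2^k$ with $PVw=tI$. Proposition \ref{trace} gives $tk\leq3B\sqrt k$.

(2) Choose $f_i$ in the unit ball of $Y^*$ with $f_i(we_i)=\|we_i\|$, and let $Vy=(f_i(y))_{i\leq k}$. Then $\|V\|\leq\sqrt k$ and $\tr(Vw)=k\mu(w)$. On a summand with exponent $q$ we have, as $q'\leq2$,
\begin{equation}\label{local}
\Big(\sum_\omega\|Ve_\omega\|^{q'}\Big)^{1/q'}\leq\Big(\sum_{i\leq k}\sum_\omega|f_i(e_\omega)|^{q'}\Big)^{1/q'}\leq k^{1/q'}.
\end{equation}
By \eqref{qj}, this is at most $2\sqrt k$ unless the summand is one of those counted in $\Delta_k(Y)$. Let $Z$ be the span of the latter, and let $P$ be the orthogonal projection of $\ell_2^k$ onto $V(Z)^\perp$. Then $[PV]\leq2\sqrt k$, and $I-P$ has rank at most $\Delta_k(Y)$. Therefore
$$
k\mu(w)\leq|\tr(PVw)|+|\tr((I-P)Vw)|\leq6\sqrt k\,\E\|w\gamma\|+\Delta_k(Y)\sqrt k\,\|w\|.
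$$
\end{proof}

We can now construct the space.

\begin{theorem}\label{compact}
There is a tower $X$ such that every compact operator $K:X\to X$ satisfies
$$
\lim_{j\to\infty}\frac{x_{n_j}(K)}{\eps_j}=0.
$$
\end{theorem}

\begin{proof}
\emph{Step 1: the construction.} Let $u_j$ be an operator of norm at most $\eta$ from $\ell_2^{n_j}$ into a stage already built. A \emph{chain over $u_j$} is a succession of extensions of orders $j,j+1,\dots,l$, where $l>j$, the last one special and the others ordinary. The extension of order $i$ is made along $u_i$. If $\ell_q^N$ is the summand it adds, then $u_{i+1}$ is defined as $\eta$ times the formal identity from $\ell_2^N$ onto that summand.

We start from $X_0=\ell_2$ and carry out tasks of two kinds.
\begin{itemize}
\item[(A)] Given $j$ and a contraction $u$ from $\ell_2^{n_j}$ into a stage already built, make a free extension. For $\nu\geq1$, let $\iota_\nu$ be the natural isometry from $\ell_2^{n_j}$ onto the $\nu$-th block of $n_j$ consecutive coordinates of the new summand.
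\item[(B)] Given a completed task (A) and $\nu\geq1$, add a chain over $u_j=\frac\eta2(u+\iota_\nu)$, whose last order $l$ exceeds all orders used before.
\end{itemize}
For each stage $X_t$ and each $j$, choose a countable dense set of contractions $\ell_2^{n_j}\to X_t$, and put the task (A) on the list infinitely many times for each of them. When a task (A) is completed, put all the corresponding tasks (B) on the list. Each task takes finitely many steps, and each step creates countably many tasks. So the tasks can be scheduled in such a way that all are eventually completed. Let $X$ be the resulting tower.

\emph{Step 2: removing one chain.} Fix a task (A), with data $j$ and $u$, in which the free extension is $X_{t+1}=X_t\oplus_1W$. Fix $\nu$, and let $l$ be the last order of the corresponding chain. We claim that there are a tower $Y$ with no special extension of order $l$, and a contraction $R:X\to Y$ which is isometric on $X_t$.

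Up to $X_t$, let $Y$ have the same stages as $X$ and let $R$ be the identity. At the next step do not enlarge $Y$, and put $R|_W=-u\iota_\nu^*$. Then $R$ is a contraction on $X_{t+1}$, and $Ru_j=0$. At the steps of the chosen chain, again do not enlarge $Y$, and put $R=0$ on the new summand. Inductively $Ru_i=0$, so $R$ also vanishes on the vertices of this chain. At every other step, make an extension of $Y$ of the same kind and order, along $Ru'$ if the original one is along $u'$, and let $R$ be the identity on the new summand. Then $R$ sends vertices to vertices. By \eqref{norm}, $R$ remains a contraction at every step, and the claim follows.

\emph{Step 3: the estimate along that chain.} Let $K$ be compact, with $\|K\|\leq1$. Let $\sigma_j$ be the supremum of $\E_\omega\|Kb_\omega\|$ over all ordinary extensions of order $j$ in $X$. For such an extension and $\|f\|\leq1$, Lemma \ref{frame}(1) and the Cauchy--Schwarz inequality give
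$$
\E_\omega|f(b_\omega)|\leq\eps_j^{-1}\big(n_j^{-1/2}+n_{j+1}^{-1/2}\big)\leq2\eps_j^{15}.
$$
Since $K^*$ is compact, for each $\delta>0$ there are finitely many functionals $f_p$ with $\|Ky\|\leq\delta\|y\|+\sum_p|f_p(y)|$ for all $y$. It follows that $\sigma_j\to0$.

With the notation of Step 2, put $\mu_i=\mu(RKu_i)$ for $j\leq i\leq l+1$. For $i\leq l$ we apply Corollary \ref{cotype}(2) in $Y$, with $\gamma=\sqrt{n_i}\,g_\omega$, where $(g_\omega)$ is the system used in the extension of order $i$ of the chain. By \eqref{param}, $\Delta_{n_i}(Y)/\sqrt{n_i}\leq2\eps_i^8$. As $u_ig_\omega=\eps_ib_\omega+e_\omega$, we obtain
$$
\mu_i\leq6\eps_i\,\E_\omega\|Kb_\omega\|+2\eps_i^8+L\mu_{i+1},\qquad L=6/\eta.
$$
The first two terms add up to at most $7\eps_i$, and for $i=j$ to at most $6\eps_j\sigma_j+2\eps_j^8$. Hence
\begin{equation}\label{chain}
\mu_j\leq\theta_j+L^{l+1-j}\mu_{l+1},\qquad\theta_j=6\eps_j\sigma_j+2\eps_j^8+7\sum_{i>j}L^{i-j}\eps_i.
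\end{equation}
Here $\theta_j$ depends only on $j$ and $K$, and $\theta_j=o(\eps_j)$ by \eqref{param}.

To estimate $\mu_{l+1}$, apply Corollary \ref{cotype}(2) with $k=m_l$ and independent signs. We have $\|u_{l+1}\gamma\|\leq m_l^{1/q_l}$. Since $Y$ has no special extension of order $l$, we also have $\Delta_{m_l}(Y)\leq\sum_{i<l}m_i\leq2n_l^{1/4}$. By \eqref{qj},
$$
\mu_{l+1}\leq6\cdot2^{-(l+1)^2}+\eps_l.
$$
Thus the last term in \eqref{chain} tends to zero as $l\to\infty$.

\emph{Step 4: conclusion.} For $y\in X$ we have $\|y\|\leq\|Ry\|+2\dist(y,X_t)$. Therefore
$$
\mu(Ku)\leq\frac2\eta\mu_j+\|K\iota_\nu\|+2\max_{i\leq n_j}\dist(Kue_i,X_t).
$$
Let $\nu\to\infty$. Then $l\to\infty$, and $\|K\iota_\nu\|\to0$ because $K$ is compact and $\iota_\nu e_i\to0$ weakly. Next let $t\to\infty$, which is possible as the task (A) is repeated infinitely often for $u$. We get $\mu(Ku)\leq2\theta_j/\eta$. This holds for a dense set of contractions $u:\ell_2^{n_j}\to X$, so \eqref{mean} gives $x_{n_j}(K)\leq2\theta_j/\eta=o(\eps_j)$.
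\end{proof}

\section{The West decomposition of a strictly singular operator}\label{s:West}

From now on, $X$ is the separable Banach space of Theorem \ref{compact}.

\begin{theorem}\label{main}
There is an operator $T:X\to X$ such that
\begin{enumerate}
\item $T$ is strictly singular, $T$ factors through $\ell_2$, and $T^2$ is compact;
\item $\liminf_k|\lambda_k(K)|/|\lambda_k(T)|=0$ for every compact operator $K$ on $X$;
\item $T+K$ has infinitely many eigenvalues for every compact operator $K$ on $X$.
\end{enumerate}
In particular, $T$ is a Riesz operator without a West decomposition.
\end{theorem}

The operator will be an extension of a diagonal operator on $X_0=\ell_2$. Put $d_j=n_j^2$ for $j\geq1$, $d_0=\eps_0=1$, and
$$
\rho_k=\sup_{j\geq0}\ \eps_j\min\big\{1,(d_j/k)^{1/4}\big\}.
$$
The sequence $(\rho_k)$ is non-increasing, $\rho_1=1$, and $(k^{1/4}\rho_k)$ is non-decreasing. Hence
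\begin{equation}\label{regular}
\rho_k\geq k^{-1/4},\qquad\sum_{i\leq k}\rho_i^2\leq2k\rho_k^2.
\end{equation}
Since $d_{j-1}\leq n_j^{1/8}$, we have $(d_{j-1}/s_j)^{1/4}\leq\eps_j$. It follows that, for all integers $j,\Lambda\geq1$,
\begin{equation}\label{plateau}
\rho_k=\eps_j\quad(s_j\leq k\leq d_j),\qquad\rho_{\Lambda d_j}\leq\max\{\Lambda^{-1/4}\eps_j,\eps_{j+1}\}.
\end{equation}
Let $D$ be the compact operator on $\ell_2$ given by $De_k=\rho_ke_k$.

\begin{proposition}\label{V}
The operator $D$ extends to an operator $V:X\to\ell_2$ with $x_k(V)\leq6\rho_k$ for every $k$.
\end{proposition}

\begin{proof}
We define $V$ on the finite towers $X_t$ by induction, so that
\begin{equation}\label{inv}
[PV]\leq2\sqrt k\,\rho_k\qquad\text{for all $k$ and all contractions }P:\ell_2\to\ell_2^k.
\end{equation}
By Corollary \ref{cotype}(1), this implies $x_k(V|_{X_t})\leq6\rho_k$. On $X_0$, \eqref{inv} follows from \eqref{HS} and \eqref{regular}. On the summand of a free extension we put $V=0$.

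Let $X_t$ be an extension of order $j$ along $u$, and let $F=Vu$. Then $a_i(F)\leq6\eta\rho_i$, so
$$
\sum_{i\leq k}a_i(F)^2\leq72\eta^2k\rho_k^2\qquad(k\geq1).
$$
For $k=s_j$ the right-hand side is less than $s_j\eps_j^2/2$, by \eqref{plateau}. Take $G$ from Lemma \ref{frame}(2), and put $Ve_\omega=FGe_\omega$. For the new vertices we get $\|Vb_\omega\|\leq1\leq2\sqrt k\,\rho_k$. For the new summand, \eqref{sparse} and \eqref{HS} give
$$
\Big(\sum_\omega\|PVe_\omega\|^{q'}\Big)^{1/q'}\leq2\|PFG\|_{HS}\leq24\eta\sqrt k\,\rho_k.
$$
Thus \eqref{inv} holds on $X_t$.

In particular $\|V|_{X_t}\|\leq6$ for all $t$, so $V$ extends to $X$. The extension satisfies \eqref{inv}, and Corollary \ref{cotype}(1) applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $J:\ell_2=X_0\to X$ be the inclusion, and let $T=JV$.

(1) The operator $T^2=JDV$ is compact. If $T$ were bounded below by $c>0$ on an infinite dimensional subspace, Dvoretzky's theorem would give $x_k(T)\geq c/2$ for every $k$. But $x_k(T)\leq6\rho_k\to0$.

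For the remaining parts, fix a compact operator $K$. By Theorem \ref{compact}, there are numbers $\delta_j\geq\eps_j$ with $\delta_j\to0$ and $x_{n_j}(K)<\delta_j\eps_j$. We consider large $j$, and write $n$, $d$, $\eps$, $\delta$ for $n_j$, $d_j$, $\eps_j$, $\delta_j$.

(2) The unit vectors of $X_0$ are eigenvectors of $T$, so $|\lambda_k(T)|\geq\rho_k$ for all $k$. In particular $|\lambda_d(T)|\geq\eps$. On the other hand, since $d=n^2$ and $\delta\eps\geq n^{-1/16}$, Theorem \ref{Weyl} gives
$$
|\lambda_d(K)|\leq C\|K\|^{2n/d}(\delta\eps)^{1-2n/d}\leq2C\delta\eps
$$
for large $j$.

(3) If the Riesz operator $T+K$ had finitely many eigenvalues, a further finite rank perturbation would make it quasinilpotent. So it is enough to reach a contradiction assuming that $Q=T+K$ is quasinilpotent.

Since $a_n(KJ)<\delta\eps$, there is a subspace $H$ of the span of $e_n,\dots,e_d$ in $X_0$ with
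$$
\dim H\geq d-2n\geq d/2,\qquad\|K|_H\|\leq\delta\eps.
$$
By \eqref{plateau}, $Th=\eps h$ for $h\in H$. Let $P_H$ be the orthogonal projection of $\ell_2$ onto $H$, and put
$$
v=P_HV:X\to H,\qquad w=\frac{K|_H}{\delta\eps}=\frac{(Q-\eps I)|_H}{\delta\eps}:H\to X.
$$
Then $\|w\|\leq1$. The matrix function $M(z)=zv(I-zQ)^{-1}w$ is entire, and
\begin{equation}\label{M}
M(1/\eps)=v(\eps I-Q)^{-1}w=-\frac{v|_H}{\delta\eps}=-\frac1\delta I_H.
\end{equation}

As in H. Cartan's identity in value distribution theory, we average Jensen's formula over a parameter. With all circles carrying their normalized measure, let
$$
g(z)=\int_{|\tau|=1}\log\big|\det(I_H-\tau M(z))\big|\,d\tau=\sum_k\log^+|\lambda_k(M(z))|.
$$
The function $g$ is continuous, non-negative and subharmonic. By \eqref{M} and the Poisson inequality on the disc of radius $2/\eps$,
$$
\frac d2\log\frac1\delta\leq g(1/\eps)\leq3\int_{|z|=2/\eps}g(z)\,dz.
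$$
Set $A_\tau=Q+\tau wv$. For each $\tau$, the determinant above equals $1$ at $z=0$. So Jensen's formula and Theorem \ref{WA} show that the mean of its log-modulus on $|z|=2/\eps$ is $\sum_k\log^+(2|\lambda_k(A_\tau)|/\eps)$. Using Fubini's theorem and \eqref{logWeyl}, we obtain
\begin{equation}\label{jensen}
\frac d2\log\frac1\delta\leq6\sup_{|\tau|=1}\sum_k\log^+\frac{2Cx_k(A_\tau)}{\eps}.
\end{equation}

Now $A_\tau=(J+\tau wP_H)V+K$, where $\|J+\tau wP_H\|\leq2$. Hence $\|A_\tau\|\leq12+\|K\|$, and
$$
x_k(A_\tau)\leq12\rho_{k-n+1}+\delta\eps\qquad(k\geq n).
$$
Fix an integer $\Lambda\geq(48C)^4$. For large $j$, \eqref{plateau} gives
$$
x_k(A_\tau)\leq13\eps\quad(k\geq2n),\qquad x_k(A_\tau)\leq\frac{\eps}{2C}\quad\big(k\geq(\Lambda+1)d\big).
$$
Consequently, the sum in \eqref{jensen} is at most
$$
2n\log\frac{2C(12+\|K\|)}{\eps}+(\Lambda+1)d\log(26C).
$$
This is $O(d)$ as $j\to\infty$, because $d=n^2$ and $\eps=n^{-1/32}$. Thus $\log(1/\delta_j)$ is bounded above, which contradicts $\delta_j\to0$.
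\end{proof}

Two other classical results on compact perturbations are affected by this example. C. L. Olsen \cite{Olsen} proved that if $A$ is a Hilbert space operator and $p(A)$ is compact for a polynomial $p$, then $p(A+K)=0$ for some compact $K$. J. G. Stampfli \cite{Stampfli} proved that every Hilbert space operator $A$ has a compact perturbation whose spectrum is the \emph{Weyl spectrum} $\bigcap_K\sigma(A+K)$, the intersection being over all compact $K$.

\begin{corollary}
The theorems of Olsen and Stampfli both fail on $X$. More precisely, $L(X)/K(X)$ contains an element of square zero which has no lifting with finite spectrum.
\end{corollary}

\begin{proof}
The class of $T$ is such an element. The Weyl spectrum of the Riesz operator $T$ is $\{0\}$, while $\sigma(T+K)$ is infinite for every compact $K$.
\end{proof}

\begin{remark}
Since all exponents are less than $4$, \eqref{local} and Proposition \ref{trace} give $\mu(w)\leq3k^{-1/4}\E\|w\gamma\|$ for every $w:\ell_2^k\to X$. Hence $X$ does not contain $\ell_\infty^k$'s uniformly, and this weaker condition cannot replace the absence of $\ell_1^k$'s in \cite{Zhong}. On the other hand, the free extensions produce a copy of $\ell_1$ in $X$. We do not know whether the West decomposition can fail on a reflexive space, or on a space with a basis.
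\end{remark}

\end{document}
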